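\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remdef}[theorem]{Remark and Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Ig}{Ig}
\newcommand{\FF}{\mathbb F}
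\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\by}{\mathbf y}
\newcommand{\scn}{\mathrm{sc}}

\begin{document}

\title{Hecke orbits and central leaves in moduli of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the closure of a Hecke orbit in a central leaf of a moduli stack of global shtukas is a union of connected components of the leaf. This is the continuous part of the Hecke orbit conjecture of Chai and Oort over function fields, and we prove it for all reductive groups, all bounds, all levels and in every characteristic.
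\end{abstract}

\maketitle

\section*{Introduction}

In positive characteristic, the objects parametrized by a Shimura variety or by a moduli stack of shtukas carry a local invariant, namely a $p$-divisible group or a local shtuka. Hecke correspondences at the remaining places move the global object and leave this invariant unchanged. For abelian varieties, Chai and Oort conjectured that nothing else constrains a Hecke orbit: it should be Zariski dense in the locus where the local invariant is constant \cite{Oo}. The \emph{continuous part} of the conjecture says that the closure of an orbit consists of connected components of that locus. The \emph{discrete part} says that every component is reached. In this paper we prove the continuous part for shtukas.

\subsubsection*{Central leaves and truncation}

Let $X$ be a smooth projective geometrically connected curve over $\FF_q$ with function field $F$, and let $S$ be a non-empty finite set of closed points. Let $\cG$ be a smooth affine group scheme over $X$ with connected fibers and reductive generic fiber $G$. We write $\Sht$ for the stack over $k=\overline{\FF}_q$ of $\cG$-shtukas whose legs lie over $S$. It contains the special fibers of the usual moduli stacks for arbitrary bounds, and level structures are encoded in the choice of $\cG$. The \emph{central leaf} $C(x)$ of $x\in\Sht(k)$ is the locus where the local shtuka at $S$ is geometrically isomorphic to that of $x$. These leaves are smooth. They were studied by Hartl and Viehmann \cite{HV}, Neupert \cite{Ne}, and Hamacher and Kim \cite{HK}.

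Viehmann and Wedhorn \cite{VW} constructed algebraic stacks of $N$-truncated local shtukas and proved that a local shtuka of given type is determined by its truncation for large $N$. In their setting the leaves are therefore the fibers of a morphism to a quotient stack of finite type. We show that, up to connected components, this morphism is a complete invariant for closures of Hecke orbits.

\subsubsection*{Hecke orbits}

The \emph{Hecke orbit} of $x$ is the set of points of $\Sht(k)$ that are linked to $x$ by an isogeny which is an isomorphism near $S$. It is contained in $C(x)$.

\begin{introthm}[Theorem~\ref{Main}]\label{IntroMain}
For every $x\in\Sht(k)$, the Zariski closure of the Hecke orbit of $x$ in $C(x)$ is a union of connected components of $C(x)$.
\end{introthm}

There is no condition on the characteristic, on the type or the ramification of $G$, or on the level at $S$. The bounds need not be minuscule, and the leaf need not be quasi-compact. We do not prove the discrete part. In this generality it is false: it already fails for a torus without weak approximation at $S$ if the level at $S$ is small. For simply connected $G$ we expect it to hold, and we leave this open.

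For Shimura varieties, the conjecture was proved by Chai \cite{Ch95} for ordinary abelian varieties, by Chai and Oort for Siegel varieties, by van Hoften \cite{vH} for ordinary points in the Hodge type case, and by D'Addezio and van Hoften \cite{DvH} for all points in the Hodge type case at odd primes of good reduction. For the discrete part see \cite{KS,vHX}. To our knowledge the question has not been treated for shtukas.

\subsection*{General results}

Our plan is that of Chai--Oort and of \cite{DvH}: a Hecke-stable subvariety has large monodromy, its formal germs are stable under a torus, and these two facts are played against each other. The tools used there do not apply here. They concern $p$-divisible groups, quasi-compact moduli spaces, and monodromy groups over fields of characteristic zero. We replace them by the following three results. By Weil restriction we may assume that $X=\PP^1_{\FF_p}$ with coordinate $z$ and that $S=\{0\}$. We write $H$ for the resulting group and put $L=k((z))$.

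\subsubsection*{Galois groups}

\begin{introthm}[Theorem~\ref{Normal}]
At a geometric generic point of a closed Hecke-stable substack, the Tannakian Galois group of the shtuka is normalized by the simply connected group $H^{\scn}$.
\end{introthm}

The model is Chai's theorem \cite{Ch05} on $\ell$-adic monodromy, whose proof uses that there are only finitely many irreducible components. Here one has to exclude, for instance, an infinite union of horocycles. We do so by constructing sequences of Hecke translates that stay in a bounded family, in the spirit of the recurrence results of Eskin and Margulis \cite{EM}.

\subsubsection*{Transcendence of periods}

The Newton cocharacter at $x$ defines a unipotent subgroup $U\subseteq H_L$. A family in $C(x)$ through $x$ has a \emph{period} $u\in U(B)$, where $B$ is a certain $L$-algebra. This follows the description of formal leaves by unipotent groups in \cite{CS,DvH,Ch24}. For families that are \'etale over a closed Hecke-stable substack we prove:

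\begin{introthm}[Theorem~\ref{Transcendence}]
No non-zero regular function on $U$ vanishes at $u$.
\end{introthm}

This takes the place of D'Addezio's parabolicity theorem \cite{DA}. The proof measures the logarithmic growth of horizontal sections, whose relation to slopes goes back to Dwork (see \cite{CT}). The lower bound for the growth comes from finite-dimensional spaces that are stable under a Cartier operator, a device used by Christol and by Anderson \cite{An}.

\subsubsection*{Rigidity}

We give explicit coordinates on the group of all possible periods. For the same families we then prove:

\begin{introthm}[Theorem~\ref{Rigidity}]
No non-zero power series over $k$ vanishes at the coordinates of $u$.
\end{introthm}

Theorem~\ref{IntroMain} follows quickly from this. The idea of comparing small automorphisms with high powers of Frobenius is taken from the rigidity theorems of Chai \cite{Ch08} and Chai--Oort (see \cite{Ch24}).

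\subsection*{Further applications}

\begin{introcor}[Corollary~\ref{Truncated}]
Let $\cG$ be constant and $S\subseteq X(\FF_q)$. For large $N$, the Hecke orbit of a shtuka of type $\mu$ is dense in a union of connected components of its fiber over the stack of $N$-truncated local shtukas.
\end{introcor}

\begin{introcor}[Corollary~\ref{Newton}]
In a bounded moduli stack of shtukas, the closure of an isogeny class in its Newton stratum is a union of connected components of the stratum.
\end{introcor}

\setcounter{tocdepth}{1}
\tableofcontents

\subsection*{Notation}

The characteristic of $k$ is $p$. Locally closed subsets of stacks carry their reduced structure. For a torsor $\cE$ and a representation $V$, the associated vector bundle is $V(\cE)$.

The valuation of $L=k((z))$ is $\ord$, and $\sigma$ acts on $L$ by raising the coefficients to the $p$-th power. An \emph{isocrystal} is a finite-dimensional $L$-vector space with a bijective $\sigma$-linear map $\varphi$. Isocrystals form a semisimple category. The simple object of slope $-d/h$ has a topological $k$-basis $(\epsilon_i)_{i\in\ZZ}$ with $z\epsilon_i=\epsilon_{i+h}$ and $\varphi\epsilon_i=\epsilon_{i-d}$ \cite[App.~B]{La}. The letter $m$ denotes a sufficiently divisible positive integer. An \emph{eigenvector of slope $\mu$} is a non-zero vector $v$ with $\varphi^mv=z^{m\mu}v$. Every isocrystal has a basis of eigenvectors.

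%=====================================================================

\section{Global shtukas and their central leaves}

\subsection{Shtukas and Hecke correspondences}

Let $X$, $S$ and $\cG$ be as in the introduction.

\begin{definition}
A \emph{shtuka} over a $k$-scheme $Y$ is a $\cG$-torsor $\cE$ on $X\times_{\FF_q}Y$ with an isomorphism $\tau\colon(\mathrm{id}\times\mathrm{Frob}_q)^*\cE\to\cE$ over $(X\setminus S)\times Y$. Its \emph{local shtuka} is its restriction to the formal disc around $S\times Y$, and its \emph{local isoshtuka} is the restriction to the punctured disc. An \emph{isogeny} is a $\tau$-equivariant isomorphism over $(X\setminus S')\times Y$ for a finite set $S'$ of closed points. It is \emph{prime to $S$} if $S'$ can be chosen disjoint from $S$.
\end{definition}

We use the following facts from \cite{AH}. Bounding the poles of $\tau$ in a faithful representation exhausts $\Sht$ by closed substacks $\Sht^{\le c}$. These are Deligne--Mumford stacks, locally of finite type over $k$ and of finite type over $\Bun_{\cG}$. All substacks that we consider lie in some $\Sht^{\le c}$. The isogenies prime to $S$ are parametrized by correspondences with finite \'etale projections, the \emph{Hecke correspondences}. A subset is \emph{Hecke-stable} if its two preimages in each of them agree. As \'etale maps are open, the closure of a Hecke-stable subset is Hecke-stable.

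For $x\in\Sht(k)$, the \emph{central leaf} $C(x)$ (resp.\ the \emph{Newton stratum} $\cN(x)$) is the set of points whose local shtuka (resp.\ local isoshtuka) is geometrically isomorphic to that of $x$.

\begin{proposition}[Hamacher--Kim]\label{Leaves}
Let $Y$ be a connected normal $k$-scheme of finite type with a morphism to $\cN(x)$.
\begin{enumerate}
\item The stratum $\cN(x)$ is locally closed. The local isoshtuka becomes constant over a connected profinite \'etale cover $Y'$ of the perfection of $Y$.
\item The leaf $C(x)$ is smooth and closed in $\cN(x)$. If $Y$ maps to $C(x)$, then the local shtuka is constant over $Y'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) is \cite[Theorem~1.1 and \S2]{HK}, applied to the Weil restrictions of $G$ along the unramified extensions $F_v/\FF_q((\varpi_v))$ for $v\in S$. If there is one leg over each point of $S$, then (2) is in \cite[Theorem~1.4]{HK}. In general it follows from (1) by the usual argument, which we recall.

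Let $J$ be the automorphism group of the local isoshtuka of $x$. The local shtuka defines a morphism from $Y'$ to the affine Grassmannian, and the preimage of $C(x)$ in $Y'$ is the preimage of the $J$-orbit of the base point. This orbit meets each closed subscheme of finite type in a finite set. Hence $C(x)$ is closed in $\cN(x)$, and the morphism is constant if $Y$ maps to $C(x)$. Deformations of a shtuka depend only on its local shtuka (Section~\ref{Sec:Def}). So the completed local rings of the reduced stack $C(x)$ at its $k$-points are all isomorphic, and $C(x)$ is smooth.
\end{proof}

\subsection{Reduction to the projective line}

Let $G^{\scn}$ be the simply connected cover of the derived group of $G$. Write the degree of $G^{\scn}\to G^{\mathrm{ad}}$ as $e=e_pe'$, where $e_p$ is a power of $p$ and $p\nmid e'$. Choose $z_1\in F$ whose set of zeros is $S$, and put
\[
z=z_1^{e_p},\qquad Q=\FF_p(z).
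\]
The exponent is needed only in Lemma~\ref{Torus}, for groups such as $\mathrm{SL}_2$ in characteristic~$2$. Let $\cH$ be the Weil restriction of $\cG$ along $z\colon X\to\PP^1_{\FF_p}$. It is smooth and affine with connected fibers \cite[A.5]{CGP}. Its generic fiber $H=\Res_{F/Q}G$ need not be reductive. We put $H^{\scn}=\Res_{F/Q}G^{\scn}$. This group extends in the same way to a group scheme $\cH^{\scn}$ over the open subset of $\PP^1$ above which $\cG$ is reductive.

An $\cH$-torsor on $\PP^1\times_{\FF_p}Y$ is a $\cG$-torsor on $X\times_{\FF_p}Y$. So an $\cH$-shtuka with leg $0$ is a cyclic chain of $[\FF_q:\FF_p]$ torsors under $\cG$, each a modification over $S$ of the $p$-Frobenius pullback of the preceding one. The $\cG$-shtukas form the closed substack on which all modifications except the last are isomorphisms. This is a condition on the local shtuka. Hence the leaf and the Hecke orbit of a $\cG$-shtuka do not change if we view it as an $\cH$-shtuka. We do so until Section~\ref{Sec:Appl}, and $\sigma$ denotes the $p$-Frobenius of the base.

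For a shtuka $\xi$ over a field $K\supseteq k$, we write $\cE_\xi$ for its torsor and $\cP_\xi$ for the fiber of $\cE_\xi$ over $K(z)$. The twists of $H$ and $H^{\scn}$ by $\cP_\xi$ are $H_\xi=\mathrm{Aut}(\cP_\xi)$ and $H_\xi^{\scn}$.

\begin{remdef}
Let $x\in\Sht(k)$. We trivialize $\cE_x$ over $k[[z]]$, so that $\tau=b\sigma$ with $b\in H(L)$. This identifies $H_x\otimes L$ with $H_L$, and the action of $\tau$ with $\varphi(g)=b\sigma(g)b^{-1}$. Let $\nu$ be the Newton cocharacter. It is the rational cocharacter of $H_L$ that induces the slope grading on all representations. Write $\fu=\bigoplus_{\lambda>0}\fu_\lambda$, where $\fu_\lambda$ is the part of slope $-\lambda$ of $(\Lie H_L,\varphi)$. By \cite[2.1.8]{CGP}, $\nu$ defines a smooth unipotent subgroup $U$ with Lie algebra $\fu$ and a smooth subgroup $P$ whose Lie algebra is the part of slope $\ge0$, and $U\times P\to H_L$ is an open immersion. Both groups are stable under $\varphi$.
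\end{remdef}

\subsection{Deformations}\label{Sec:Def}

Let $A'$ be a local Artin $k$-algebra with residue field $k$, and let $(\cE,\tau)$ be a deformation of $x$ over $A'$. For large $n$, the torsor $\sigma^{n*}\cE$ is the constant deformation of $\sigma^{n*}\cE_x$. So there is a unique $\tau$-equivariant isomorphism
\begin{equation}\label{Eq:s}
s=\tau^n\circ\tau_x^{-n}\colon\cE_x\otimes A'\longrightarrow\cE\qquad\text{over $(\PP^1\setminus0)_{A'}$}
\end{equation}
that lifts the identity. By Beauville--Laszlo gluing, the deformations of $x$ over $A'$ thus correspond to the cosets $g\,\cH(A'[[z]])$, where $g\in H(A'((z)))$ reduces to $1$. In this way the formal completion $\widehat Z_x$ of a closed substack $Z\ni x$ becomes a subfunctor of the affine Grassmannian of $\cH$. We also evaluate it on filtered unions of Artin algebras.

\begin{lemma}\label{Stabilizer}
Let $Z\ni x$ be closed and Hecke-stable, and let $\alpha$ be a self-isogeny of $x$ that is prime to $S$. Then $\alpha\in\cH(k[[z]])$ and $\varphi(\alpha)=\alpha$, and left multiplication by $\alpha$ is an automorphism of $\widehat Z_x$.
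\end{lemma}

\begin{proof}
The first two claims hold by definition. The deformations given by $g$ and by $\alpha g$ are linked by the isogeny $\alpha$, which is prime to $S$. So they are the two projections of an $A'$-point of a Hecke correspondence. The two preimages of $Z$ in the correspondence are reduced and have the same points, so they are equal.
\end{proof}

\subsection{Self-isogenies}

\begin{lemma}\label{Torus}
Let $x\in\Sht(k)$.
\begin{enumerate}
\item The centralizer in $H_x$ of the group of self-isogenies of $x$ is commutative.
\item There is an algebraic family $(\theta_a)$ of automorphisms of $H_x$, parametrized by an open neighborhood of $0$ in $\mathbb A^1_Q$ and compatible with $\tau$, with the following properties.
\begin{enumerate}
\item One has $\theta_0=\mathrm{id}$. For large $n$, the automorphism $\theta_{z^n}$ is conjugation by a self-isogeny that is prime to $S$.
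\item The derivative $\theta'=\frac{d}{da}\Lie(\theta_a)|_{a=0}$ is bijective on each $\fu_\lambda$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a model of $x$ over $\FF_{p^m}$. View its generic fiber as a $G$-torsor over $F\otimes_{\FF_p}\FF_{p^m}$, with automorphism group $G_x$. Then $\gamma=\tau^m$ is a point of $G_x$. Unipotent elements have finite order in characteristic $p$. So after enlarging $m$ we may assume that $\gamma$ generates a Zariski dense subgroup of a torus. The centralizer of $\gamma$ is then reductive of maximal rank, and $\tau$ is a descent datum on it with respect to $F$. Let $T$ be a maximal torus of the descended group. It becomes a maximal torus of $G_x$, and $T(F)$ consists of self-isogenies. As $T(F)$ is Zariski dense in $T$, its centralizer in $H_x$ is the base change of $\Res_{F/Q}T$. This proves (1).

Let $\bar T$ be the quotient of $T$ by the center of $G$. The $e$-th power map of $\bar T$ factors through $T$. Choose a finite separable extension $F'/F$ that splits $\bar T$, and consider the norm
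\[
\Nm\colon\Res_{F'/F}\mathbb G_m^l\cong\Res_{F'/F}\bar T_{F'}\longrightarrow\bar T.
\]
It is surjective on Lie algebras. Every root $\beta$ is primitive in the character group of $\bar T$, so $d\beta\neq0$. Hence there is $c\in F'^{\,l}$ with $d\beta(d\Nm(c))\ne0$ for all $\beta$. Let $\theta_a$ be conjugation by $\Nm(1+ac^{e_p})^{e'}$.

For $a=z^n$ this element equals $\Nm(1+z_1^nc)^e$. It is therefore the image of an element of $T(F)$, and these elements tend to $1$ at all places of $S$. This gives (a). On the root space of $\beta$, the map $\theta'$ is multiplication by $e'\,d\beta(d\Nm(c))^{e_p}\neq0$. So its kernel is the Lie algebra of $T$, which has slope $0$. Since $\theta'$ commutes with $\varphi$, we obtain (b).
\end{proof}

%=====================================================================

\section{Galois groups of Hecke-stable substacks}

\subsection{Hecke translates in a bounded family}

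Let $\xi$ be a shtuka over an algebraically closed field $K\supseteq k$. Let $\cW$ be a representation of $\cH$ on a vector bundle, and let $\ell\subseteq\cW(\cP_\xi)$ be a $\tau$-stable line. Given an isogeny $\xi\to\xi'$, we write $\deg_{\xi'}\ell$ for the degree of the line subbundle of $\cW(\cE_{\xi'})$ with generic fiber $\ell$.

\begin{lemma}\label{Recurrence}
Suppose that $H_\xi^{\scn}$ does not fix $\ell$ pointwise. Then there are isogenies $\xi\to\xi_n$, prime to $S$, such that $\deg_{\xi_n}\ell\to-\infty$ and all $\cE_{\xi_n}$ lie in one quasi-compact open substack of $\Bun_{\cH}$.
\end{lemma}

\begin{proof}
By \cite[\S2]{AH} there is a faithful representation $\cH\to\mathrm{SL}(\cV)$ such that $\Bun_\cH\to\Bun_{\mathrm{GL}(\cV)}$ is of finite type. Let $r$ be the rank of $\cV$.

\emph{Step 1: choice of a place.} By Chebotarev's theorem there are infinitely many closed points $w\ne0$ of $\PP^1$ such that $\cG$ is split reductive over the completed local rings at all points above $w$. Let $O_w$ be the completed local ring at $w$, with uniformizer $\varpi$ and residue field $\FF_w$. The sum of the positive coroots gives a cocharacter $\chi$ of $\cH^{\scn}_{O_w}$ that is conjugate to its inverse. Let $\cU^\pm$ be the unipotent subgroups on which $\chi$ has positive, resp.\ negative weights. They generate the geometric special fiber of $\cH^{\scn}$, because a simply connected Chevalley group over a local ring is generated by its root subgroups. The weights of $\chi$ on $\cW$ and on the $\bigwedge^i\cV$ are bounded in absolute value by a number $j_0$ that does not depend on $w$.

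We fix $w$ such that $\#\FF_w>2rj_0$ and such that the reduction of $\ell$ at $w$ is not fixed pointwise by the twist of $\cH^{\scn}$. The second condition excludes only finitely many $w$.

Let $\bar v$ be a non-zero vector in the fiber at $w$ of one of these representations. Let $j$ be the largest weight of $\chi$ on the $\cH^{\scn}_{\FF_w}$-subrepresentation generated by $\bar v$. Then $j\ge0$. If $j=0$, all weights of that subrepresentation vanish, so $\cU^\pm$ act trivially and $\bar v$ is fixed. By density of the big cell, the component of weight $j$ of $h\bar v$ does not vanish identically for $h\in\cU^+_{\FF_w}$. In $\chi$-homogeneous coordinates on this affine space, it is a polynomial of degree at most $2j_0$. So for any $r$ vectors $\bar v$ there is an $h\in\cU^+(O_w)$ for which all these components are non-zero.

\emph{Step 2: one modification.} By Lang's theorem we can trivialize $(\cE_\xi,\tau)$ on the formal neighborhood of $w$. A $\tau$-stable line $\ell'$ is then spanned by a primitive vector $v$ defined over $O_w$. Regluing along $g\in H(O_w[1/\varpi])$ gives an isogeny $\xi\to\xi'$, prime to $S$, with
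\[
\deg_{\xi'}\ell'-\deg_\xi\ell'=\deg(w)\cdot\ord_w(g^{-1}v).
\]
Write $\cV(\cE_\xi)=\bigoplus\cO(a_i)$ with $a_1\ge\dots\ge a_r$, and let $\cF_i$ be the sum of the first $i$ summands. Let $c_0\ge1$ bound the pole order of $\tau$ on $\cV(\cE_\xi)$. The same bound works for $\xi'$. If $a_i-a_{i+1}>c_0$, then the map $\sigma^*\cF_i\to(\cV(\cE_\xi)/\cF_i)(c_0)$ vanishes, so $\cF_i$ is generically $\tau$-stable.

Apply Step 1 to $\ell$ and to the lines $\det\cF_i$ for these $i$, and put $g^{-1}=\chi(\varpi)^{-1}h$. Then the degrees of these $\cF_i$ do not increase, and the degree of $\ell$ decreases strictly. Moreover, the reduction of the new primitive generator of $\ell$ has only components of positive weight, so it is again not fixed. We can therefore iterate, and we obtain a sequence with $\deg_{\xi_n}\ell\to-\infty$.

\emph{Step 3: boundedness.} Use primes for the data attached to $\xi'$. Each of the bundles $\cV(\cE_\xi)$ and $\cV(\cE_{\xi'})$ embeds into the twist of the other by the divisor $j_0w$. Let $c_1$ be the degree of this divisor. Then $|a_i-a_i'|\le c_1$. Put $c_2=c_0+2c_1$ and
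\[
\mathrm{ht}(\xi)=\max_{0\le i\le r}\bigl(\deg\cF_i-c_2\,i(r-i)\bigr)\ge0.
\]
We claim that $\mathrm{ht}(\xi')\le\mathrm{ht}(\xi)$. We may assume that $\mathrm{ht}(\xi')>0$, so the maximum for $\xi'$ is attained at some $0<i<r$. Comparing with $i\pm1$ gives $a'_i-a'_{i+1}\ge2c_2$. Hence $a_i-a_{i+1}>c_0$ and $a_i'>a_{i+1}+c_1$. By the second inequality, $\cF_i'$ and $\cF_i$ have the same generic fiber. By the first inequality and Step 2, we get $\deg\cF_i'\le\deg\cF_i$. This proves the claim. So only finitely many splitting types occur for the $\cV(\cE_{\xi_n})$.
\end{proof}

\subsection{The Galois group of a shtuka}

\begin{remdef}
The finite-dimensional $K(z)$-vector spaces with a bijective $\sigma$-linear endomorphism form a Tannakian category over $Q$. Let $\Pi$ be the affine $K(z)$-group scheme of tensor automorphisms of the forgetful functor. It preserves all subobjects and commutes with all morphisms. The tensor functor $V\mapsto(V(\cP_\xi),\tau)$ gives a homomorphism $\Pi\to H_\xi$. Its image $\Gamma_\xi$ is the \emph{Galois group} of $\xi$.

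This closed subgroup scheme is $\tau$-stable and invariant under isogenies. The slope grading is functorial and compatible with tensor products. So over $K((z))$ the Newton cocharacter $\nu_\xi$ factors through $\Gamma_\xi$.
\end{remdef}

\begin{theorem}\label{Normal}
Let $Z$ be a closed Hecke-stable substack. Let $\xi\in Z(K)$ lie over the generic point of an irreducible component, where $K$ is an algebraic closure of the function field of that component. Then $H^{\scn}_\xi$ normalizes $\Gamma_\xi$.
\end{theorem}

\begin{proof}
Let $H$ act on $\cO(H)$ by conjugation. Choose a finite-dimensional subrepresentation $V_0$ such that $V_0(\cP_\xi)\subseteq\cO(H_\xi)$ contains generators of the ideal of $\Gamma_\xi$. Extend it to a representation $\cV_0$ of $\cH$ on a vector bundle. For any shtuka $\xi'$ over $K$, let $d(\xi')$ be the degree of the subbundle of $\cV_0(\cE_{\xi'})$ whose generic fiber consists of the functions that vanish on $\Gamma_{\xi'}$. Let $\ell$ be the determinant of this generic fiber for $\xi'=\xi$. It is a $\tau$-stable line, and its stabilizer normalizes $\Gamma_\xi$.

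Suppose that $H^{\scn}_\xi$ does not fix $\ell$. Lemma~\ref{Recurrence} gives translates $\xi_n$ in a quasi-compact open subset of $Z$ with $d(\xi_n)=\deg_{\xi_n}\ell\to-\infty$. Hecke correspondences are \'etale, so each $\xi_n$ lies over a generic point of $Z$, and $K$ is algebraic over the residue field of that point. A quasi-compact open subset contains only finitely many generic points. So up to isomorphism and automorphisms of $K$ there are only finitely many $\xi_n$. But $d$ is invariant under both operations, which is a contradiction.
\end{proof}

\subsection{The Zariski closure of the horizontal section}

\begin{definition}
A \emph{pointed family} at $x\in\Sht(k)$ consists of a smooth connected affine $k$-scheme $Y=\Spec A$, a morphism $Y\to C(x)$, a $k$-point of $Y$ over $x$ (again called $x$), and \'etale coordinates $t=(t_1,\dots,t_d)$ on $Y$ that vanish at this point. We call it \emph{Hecke-generic} if $Y$ is \'etale over a closed Hecke-stable substack.
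\end{definition}

For a pointed family, let $\cP$ be its torsor over $A\otimes_kk(z)$, and put $\cI=\Isom(\cP_x,\cP)$. This is a right $H_x$-torsor over $A\otimes_kk(z)$ on which $\tau$ acts. Its fiber over $x$ is $H_x$. The isomorphisms \eqref{Eq:s} define a $\tau$-invariant point $s\in\cI(k(z)[[t]])$ with constant term $1$, the \emph{horizontal section}. We write $\cI_L$ for the base change of $\cI$ to $A\otimes_kL$.

\begin{proposition}\label{Dense}
Suppose that the family is Hecke-generic. Then every regular function on $\cI_L$ that vanishes at $s\in\cI_L(L[[t]])$ vanishes on the subset $U(L)$ of the fiber $H_L$ over $x$.
\end{proposition}

\begin{proof}
Let $\mathfrak j$ be the kernel of $s^*\colon\cO(\cI)\to k(z)[[t]]$. The map $k(z)[[t]]\otimes_{k(z)}L\to L[[t]]$ is injective. So the Zariski closure $\cY$ of $s$ in $\cI_L$ has ideal $\mathfrak j\otimes L$. It is integral and dominates $\Spec(A\otimes_kL)$. Let $K$ be an algebraic closure of the function field of $Y$, let $\xi$ be the corresponding shtuka, and let $\Omega$ be an algebraic closure of $K((z))$. As $A\otimes_kL\to\Omega$ is injective, $\cY_\Omega$ is a geometric generic fiber of $\cY$.

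The ideal $\mathfrak j$ is stable under $\tau$. So its base change to $K(z)$ is a union of subobjects of objects $V(\cP_\xi\times\cP_x)$, where $V\subseteq\cO(H)$ runs through the finite-dimensional subrepresentations for $H\times H$. Hence $\cY_\Omega$ is stable under the image $\Gamma'$ of $\Pi$ in $H_\xi\times H_x$, acting by $q\mapsto g_1qg_2^{-1}$. The first projection $\Gamma'\to\Gamma_\xi$ is surjective. The second has commutative image by Lemma~\ref{Torus}(1). Therefore $\cY_\Omega$ is stable under left multiplication by the commutator subgroup $\Gamma''$ of $\Gamma_\xi(\Omega)$.

Let $U_\xi$ be the analogue of $U$ for $\xi$. It lies in the image of $H_\xi^{\scn}$. For a general point $\gamma$ in the image of $\nu_\xi$, the map $h\mapsto h\gamma h^{-1}\gamma^{-1}$ is surjective on $U_\xi(\Omega)$, as one sees on the graded pieces of the filtration by weights. So Theorem~\ref{Normal} gives first $U_\xi(\Omega)\subseteq\Gamma_\xi(\Omega)$, and then $U_\xi(\Omega)\subseteq\Gamma''$. The group $H_\xi(\Omega)$ is the product of the image of $H^{\scn}_\xi(\Omega)$, which normalizes $\Gamma''$, and the centralizer of $\nu_\xi$, which normalizes $U_\xi$. Hence $\Gamma''$ contains all conjugates of $U_\xi(\Omega)$.

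Since $\xi$ lies in $C(x)$, the group $qUq^{-1}$ is such a conjugate for every $q\in\cI(\Omega)$. For $q\in\cY_\Omega(\Omega)$ and $h\in U(L)$ we obtain $qh=(qhq^{-1})q\in\cY_\Omega(\Omega)$. The generic fiber is dense in $\cY$, so $\cY h\subseteq\cY$. Finally, $\cY$ contains the point $1$ of the fiber over $x$.
\end{proof}

%=====================================================================

\section{Periods}

\subsection{The period ring}

Fix positive real numbers $\omega_1,\dots,\omega_d$ that are linearly independent over $\mathbb Q$. For $I\in\ZZ[1/p]_{\ge0}^d$ put $|I|=\sum\omega_iI_i$. Let $R$ be the ring of series $\sum a_It^I$ with $a_I\in k$ that have only finitely many terms with $|I|$ below any given bound. It is the completed perfection of $k[[t]]$, and it is strictly henselian. Let $\fm$ be its maximal ideal. The rule $\val(t^I)=|I|$ defines a valuation on $R$ for which distinct monomials have distinct values. For $c>0$, the ring $R_c=R/\{\val\ge c\}$ is a filtered union of Artin algebras. Put
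\[
B=\varprojlim_cR_c((z)).
\]
Thus $B$ consists of the series $h=\sum h_It^I$ with $h_I\in L$ such that, for every $c$, only finitely many $I$ satisfy $|I|\le c$ and $\ord h_I\le c$. It contains $L[[t]]$ and $R((z))$. The Frobenius acts by $\sigma(h)=\sum\sigma(h_I)t^{pI}$.

\begin{definition}
Let $\lambda\ge0$. An element $h\in B$ has \emph{growth $\le\lambda$} if there is a constant $c$ with $\ord h_I\ge-\lambda\log_p(1+|I|)-c$ for all $I$.
\end{definition}

Elements of $R((z))$ have growth $\le0$. A product of elements of growth $\le\lambda$ and $\le\lambda'$ has growth $\le\lambda+\lambda'$.

\begin{lemma}\label{Growth}
Let $h\in B$ satisfy $\sigma^m(h)=z^{m\lambda}h$.
\begin{enumerate}
\item If $\lambda\ge0$, then $h$ has growth $\le\lambda$.
\item If $\lambda=0$, then $h\in L$. If $\lambda<0$, then $h=0$.
\item If $\lambda>0$ and $h\in R((z))$, then $h=0$.
\end{enumerate}
\end{lemma}

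\begin{proof}
We have $\ord h_{p^{mn}I}=\ord h_I-mn\lambda$ for all $n\in\ZZ$. As $\ord h_I$ is bounded below for $|I|\le1$, this gives (1). Letting $n\to-\infty$ gives (2), and letting $n\to\infty$ gives (3).
\end{proof}

\subsection{Coordinates on the group of periods}

The \emph{group of periods} is
\[
\widetilde U=\{u\in U(B):\varphi(u)=u\}.
\]
The cocharacter $\nu$ defines a grading of $\cO(U)$ in non-negative degrees. The part of degree $\lambda$ is an isocrystal of slope $\lambda$, and the part of degree $0$ is $L$. By semisimplicity we can lift the cotangent space $\fu^\vee$ to a sub-isocrystal of the augmentation ideal. This gives a graded $\varphi$-equivariant isomorphism of schemes $U\cong\fu$, which we fix. In these coordinates,
\[
(gg')_\lambda=g_\lambda+g'_\lambda+(\text{terms in the components of degree}<\lambda).
\]
Let $\lambda_1<\dots<\lambda_r$ be the numbers with $\fu_\lambda\neq0$. Then $U_j=\bigoplus_{i\le j}\fu_{\lambda_i}$ is a quotient group of $U$. Its subgroup $\fu_{\lambda_j}$ is central, and multiplication by an element of $\fu_{\lambda_j}$ is addition.

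Decompose $\fu_{\lambda_j}$ into simple isocrystals. In each of them take as many consecutive vectors $\epsilon_i$ as the numerator of $\lambda_j$. This yields finitely many eigenvectors $e_{jl}$ such that the $\varphi^ie_{jl}$ with $i\in\ZZ$ form a topological $k$-basis of $\fu_{\lambda_j}$. Those with $i<0$ span a $k[[z]]$-lattice $\Lambda_j$. Put $\Lambda=\bigoplus_j\Lambda_j$, and write $\Lambda(A')=\Lambda\otimes_{k[[z]]}A'[[z]]$ for a $k$-algebra $A'$.

We apply a high power of $\varphi$ to the $e_{jl}$, successively for $j=2,\dots,r$. Then $\Lambda$ is stable under the polynomials that define multiplication and inversion. Next we apply one high power of $\varphi^{-1}$ to all $e_{jl}$. After this,
\begin{equation}\label{Eq:Lambda}
\Lambda(A')\text{ is a subgroup of }U(A'((z)))\cap\cH(A'[[z]])\text{ for all }A'.
\end{equation}

Let $D$ be the total number of the $e_{jl}$. Let $y=(y_1,\dots,y_r)$ be $D$ variables, grouped in blocks $y_j=(y_{jl})_l$. For $y\in\fm^D$ put $n(y)=\sum y_{jl}e_{jl}\in U(R((z)))$ and
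\begin{align*}
g(y)&=\cdots\varphi^2(n(y))\,\varphi(n(y))\,n(y),\\
u(y)&=g(y)\,\varphi^{-1}(n(y))\,\varphi^{-2}(n(y))\cdots.
\end{align*}
The first product is finite over each $R_c$, and there it depends only on the image of $y$ in $R_c^D$. The remaining product converges $z$-adically in $\Lambda(R)$. Hence $u(y)\in\widetilde U$ and $u(y)\in g(y)\Lambda(R)$. We use the same notation for the groups $U_j$. The image of $u(y)$ in $U_j$ is $u(y_1,\dots,y_j)$.

\begin{proposition}\label{Coordinates}
The following assertions hold in each $U_j$.
\begin{enumerate}
\item If $\eta$ is supported in the block $y_j$, then $u(y+\eta)=u(y)u(\eta)$ and $u(\eta^{p^m})=z^{m\lambda_j}u(\eta)$.
\item Every element of $\widetilde U_j$ equals $u(y)$ for a unique $y$, which we call its \emph{coordinates}.
\item If the image of $u(y)^{-1}u(y')$ over $R_c$ lies in $\Lambda(R_c)$, then $y=y'$ in $R_c$.
\end{enumerate}
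\end{proposition}

\begin{proof}
For $\eta$ as in (1), the element $n(\eta)$ is central, and
\begin{equation}\label{Eq:Abelian}
u(\eta)=\sum_{i\in\ZZ}\sum_l\eta_l^{p^i}\varphi^ie_{jl}.
\end{equation}
As $\varphi^{-m}e_{jl}=z^{m\lambda_j}e_{jl}$, we get (1).

An element of $\fu_{\lambda_j}\otimes B$ is a sum $\sum a_{il}\varphi^ie_{jl}$ with $a_{il}\in R$ and $a_{il}\to0$ for $i\to\infty$. It is fixed by $\varphi$ if and only if $a_{i+1,l}=a_{il}^p$. So the fixed elements are the $u(\eta)$, with unique $\eta$. Now (2) follows from (1) by induction on $j$.

In (3) we may assume by induction that $\eta=y'-y$ is supported in the last block over $R_c$. Then $g(y)^{-1}g(y')=\sum_{i\ge0}\sum_l\eta_l^{p^i}\varphi^ie_{jl}$ over $R_c$. This element lies in $\Lambda(R_c)$, so $\eta=0$ in $R_c$.
\end{proof}

\begin{remdef}\label{Theta}
The formula for $g(y)$ makes sense over every Artin quotient of $k[[y]]$. By Section~\ref{Sec:Def} it defines a formal deformation $\Theta\colon\Spf k[[y]]\to\Sht$ of $x$. By \eqref{Eq:Lambda}, its value at $y\in\fm^D$ is, over each $R_c$, the deformation given by $u(y)$.
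\end{remdef}

\subsection{The period of a pointed family}

Consider a pointed family. By Proposition~\ref{Leaves}, its local shtuka is constant over the perfect strictly henselian ring $R$. Let $\iota$ be an isomorphism from the local shtuka of $x$ to it, normalized to be the identity modulo $\fm$. Then $\iota\in\cI_L(R((z)))$, and we can form $u=s^{-1}\iota\in H(B)$.

\begin{proposition}\label{Period}
The element $u$ lies in $\widetilde U$. It is the only element of $\widetilde U$ that defines, over every $R_c$, the same deformation of $x$ as the given family.
\end{proposition}

\begin{proof}
By construction, $u$ defines this deformation, is fixed by $\varphi$, and has constant term $1$. Let $V$ be a faithful representation, and write $u-1$ in a basis of eigenvectors of $\mathrm{End}(V_L)$. By Lemma~\ref{Growth}(2), only negative slopes occur. So $u$ lies in the unipotent subgroup of $\mathrm{GL}(V_L)$ defined by $\nu$. The intersection of this subgroup with $H_L$ is $U$. If $u'\in\widetilde U$ defines the same deformations, then $u^{-1}u'\in\widetilde U\cap\cH(R[[z]])$. This group is trivial by Lemma~\ref{Growth}(3).
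\end{proof}

\begin{definition}
We call $u$ the \emph{period} of the family, and write $\by\in\fm^D$ for its coordinates. The \emph{ideal of relations} $\fr$ is the kernel of the map $k[[y]]\to R$ that sends $y$ to $\by$.
\end{definition}

\begin{lemma}\label{Invariance}
Suppose that the family is Hecke-generic, and let $\alpha$ be a self-isogeny of $x$ that is prime to $S$. Then the coordinates of $\alpha u\alpha^{-1}$ are a zero of $\fr$.
\end{lemma}

\begin{proof}
By Lemma~\ref{Stabilizer}, $\alpha$ induces an automorphism $\alpha^*$ of $k[[t]]$. It extends to $R$ and to $B$. The elements $\alpha^*(u)=u(\alpha^*\by)$ and $\alpha u\alpha^{-1}$ of $\widetilde U$ define the same deformations. So they are equal, as in the preceding proof. For $f\in\fr$ we have $f(\alpha^*\by)=\alpha^*f(\by)=0$.
\end{proof}

%=====================================================================

\section{Transcendence of periods}

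\begin{theorem}\label{Transcendence}
Let $u$ be the period of a Hecke-generic pointed family. Then $\Psi(u)\ne0$ for every non-zero $\Psi\in\cO(U)$.
\end{theorem}

\begin{proof}
The functions that vanish at $u$ form a $\varphi$-stable subspace of $\cO(U)$. If it is non-zero, it contains an eigenvector $\Psi$, necessarily of slope $\mu>0$. We construct from $\Psi$ a power series whose growth is smaller than $\mu$, and then show that its growth is at least $\mu$.

\emph{Step 1: a representation.} For $g\in H_L$, let $\Delta(g)$ be the determinant of the map $\fu\to\Lie H_L/\Lie P=\fu$ induced by $\Ad(g^{-1})$. Then $\Delta(hgg')=\Delta(g)\Delta(g')$ for $h\in U$ and $g'\in P$. If $\Delta(g)\neq0$, then the double coset $UgP$ is open, so it equals $UP$. Hence $UP$ is the non-vanishing locus of $\Delta$. For large $n$, the function $hg'\mapsto\Psi(h)\Delta(g')^n$ on $UP$ therefore extends to a function $v$ on $H_L$.

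Consider the space of functions on $H_L$ that transform by $\Delta^n$ under right translation by $P$. The group $H_L$ acts on it by left translation, compatibly with $\varphi$. Restriction to $U$ embeds it into $\cO(U)$, equivariantly for $U$ and $\varphi$. Let $V$ be a finite-dimensional subspace that is stable under $H_L$ and $\varphi$ and contains $v$ and $v_0=\Delta^n$. It has the following properties.
\begin{enumerate}
\item[(a)] The slopes of $V$ are non-negative. The part of slope $0$ is $Lv_0$, and the projection onto it is evaluation at $1$.
\item[(b)] The span of $U(L)v$ contains $v_0$.
\end{enumerate}
For (b), note that this span contains a non-zero $U$-invariant vector, and invariant functions on $U$ are constant.

Let $M$ be the module of morphisms $f\colon\cI_L\to V^\vee$ with $f(qg)=g^{-1}f(q)$. It is a finite projective $A\otimes_kL$-module with an isomorphism $\tau\colon\sigma^*M\to M$, and $(\tau f)(s)=\varphi(f(s))$. For $f\in M$ and $v'\in V$ write
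\[
\langle f(s),v'\rangle=\sum_{J\in\ZZ_{\ge0}^d}c_J(f,v')\,t^J\in L[[t]].
\]
Here $c_0(f,v')=\langle f(1),v'\rangle$, where $1$ is the unit in the fiber over $x$. Fix $f_0\in M$ with $c_0(f_0,v_0)\ne0$.

\emph{Step 2: the upper bound.} Since $s=\iota u^{-1}$, we have $\langle f_0(s),v\rangle=\langle f_0(\iota),u^{-1}v\rangle$. The coordinates of $f_0(\iota)$ lie in $R((z))$. Expand $u^{-1}v$ in a basis of eigenvectors. The coefficient $h$ of an eigenvector of slope $\mu'$ satisfies $\sigma^m(h)=z^{m(\mu-\mu')}h$. By (a), the only coefficient with $\mu'\le0$ is $(u^{-1}v)(1)=\Psi(u)=0$. So Lemma~\ref{Growth} shows that $\langle f_0(s),v\rangle$ has growth $\le\mu_1$ for some $\mu_1<\mu$. In particular, for each fixed $J$,
\begin{equation}\label{Eq:Upper}
\ord c_{p^nJ}(f_0,v)\ge-n\mu_1-O(1)\qquad(n\to\infty).
\end{equation}

\emph{Step 3: a Cartier operator.} The monomials $t^J$ with $0\le J_i<p$ form a basis of $A\otimes_kL$ over its image under $\sigma$. So every $f\in M$ can be written uniquely as $\sum_Jt^J\tau(f^{J})$ with $f^J\in M$, where $J$ runs through these exponents. Put $\psi(f)=f^0$. Then $\psi$ is additive, and $\psi(\sigma(a)f)=a\psi(f)$ for $a\in A\otimes_kL$. Comparing coefficients gives $c_{pJ}(f,\varphi v')=\sigma(c_J(\psi f,v'))$ for all $J$. Hence
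\begin{equation}\label{Eq:Cartier}
c_{p^nJ}(f,\varphi^nv')=\sigma^n\bigl(c_J(\psi^nf,v')\bigr).
\end{equation}

We claim that $f_0$ lies in a finite-dimensional $\psi$-stable $L$-subspace $M'$ of $M$. Choose generators $a_1,a_2,\dots$ of the $k$-algebra $A$ and generators $m_1,m_2,\dots$ of $M$, finitely many of each. Let $M_j$ be the $L$-span of the elements $a^Im_i$, where the monomial $a^I$ has degree at most $j$. Write $I=pI'+I''$ with $0\le I''_l<p$. Then $\psi(a^Im_i)=a^{I'}\psi(a^{I''}m_i)$. So $\psi(M_j)\subseteq M_{j/p+c}$ for a constant $c$, and we can take $M'=M_j$ for large $j$.

\emph{Step 4: the lower bound.} Suppose that $f\in M'$ satisfies $c_J(f,v)=0$ for all $J$. Then the function $q\mapsto\langle f(q),v\rangle$ on $\cI_L$ vanishes at $s$. By Proposition~\ref{Dense}, we have $\langle f(1),hv\rangle=0$ for all $h\in U(L)$. By (b), $c_0(f,v_0)=0$. As $M'$ is finite-dimensional, there are thus a finite set $\mathcal J$ and elements $\alpha_J\in L$ with
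\[
c_0(f,v_0)=\sum_{J\in\mathcal J}\alpha_J\,c_J(f,v)\qquad\text{for all $f\in M'$}.
\]
Take $f=\psi^nf_0$ with $m\mid n$, apply $\sigma^n$, and use \eqref{Eq:Cartier}. Since $\varphi v_0=v_0$ and $\varphi^nv=z^{n\mu}v$, we obtain
\[
0\neq c_0(f_0,v_0)=z^{n\mu}\sum_{J\in\mathcal J}\sigma^n(\alpha_J)\,c_{p^nJ}(f_0,v).
\]
By \eqref{Eq:Upper}, the right-hand side tends to $0$ as $n\to\infty$. This is a contradiction.
\end{proof}

%=====================================================================

\section{Rigidity}

\begin{theorem}\label{Rigidity}
The ideal of relations $\fr$ of a Hecke-generic pointed family is zero.
\end{theorem}

\begin{proof}
Put $\fr_j=\fr\cap k[[y_1,\dots,y_j]]$, so that $\fr_0=0$. We assume that $\fr_{j-1}=0$ and prove that $\fr_j=0$. We work in $U_j$, put $\lambda=\lambda_j$, and keep the notation $u$ and $\by$ for the images of the period and of its coordinates. Let $y'$ be a second copy of the block $y_j$, and let $y+y'$ denote addition in this block. For $f\in\fr_j$ write
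\[
f(\by+y')=\sum_It^If_I(y'),\qquad f_I\in k[[y']].
\]
Let $\fs\subseteq k[[y']]$ be the ideal generated by all $f_I$ for all $f\in\fr_j$.

It suffices to show that $\fs=0$. Indeed, in that case the substitution $y'\mapsto y'-\by_j$ gives $f(\by_1,\dots,\by_{j-1},y')=0$ in $R[[y']]$. So the coefficients of $f$, as a series in $y_j$, lie in $\fr_{j-1}=0$.

\emph{Step 1: $\fs$ defines a subgroup.} Let $A'$ be a local Artin $k$-algebra with residue field $k$. The kernel of $k[[y_1,\dots,y_j]]\otimes A'\to R\otimes A'$ is $\fr_j\otimes A'$. So an $A'$-point of the formal additive group $\Spf k[[y']]$ is a zero of $\fs$ if and only if translation by it maps $\fr_j\otimes A'$ into itself. These points form a submonoid of a group of exponent $p$. Hence $\fs$ defines a closed formal subgroup.

Suppose from now on that $\fs\ne0$. The quotient by this subgroup is then a non-trivial connected formal group that is killed by the Verschiebung. By Dieudonn\'e theory \cite[Ch.~III]{Fo}, such a group has a non-zero homomorphism to $\widehat{\mathbb G}_a$. So $\fs$ contains a non-zero additive series
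\[
\Phi(y')=\sum_{i\ge0}\sum_lc_{il}\,y_l'^{\,p^i}.
\]

\emph{Step 2: zeros of $\fs$.} Let $(\theta_a)$ be as in Lemma~\ref{Torus}. These automorphisms are compatible with $\varphi$, hence with $\nu$. So they act on $U_j$ and preserve the grading. Put $\kappa(a,g)=g^{-1}\theta_a(g)$. Its component of degree $\lambda'$ is a homogeneous polynomial of degree $\lambda'$ in the coordinates of $g$. The coefficients of this polynomial are rational functions of $a$ that are regular and vanish at $a=0$. Let
\[
\delta(g)=\tfrac{\partial}{\partial a}\kappa(0,g)_\lambda\in\fu_\lambda.
\]
This is a $\varphi$-equivariant polynomial map $U_j\to\fu_\lambda$ with linear term $g\mapsto\theta'(g_\lambda)$. By Proposition~\ref{Coordinates}, for each $i\in\ZZ$ there is an $\eta_i$ in the last block with
\[
z^i\delta(u)=u(\eta_i).
\]
We claim that $\eta_i$ is a zero of $\fs$.

Let $n$ be a large multiple of $m$, and put $a=z^{i+n\lambda}$. Proposition~\ref{Coordinates}(1) gives $a\delta(u)=u(\eta_i^{p^n})$. Therefore
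\begin{equation}\label{Eq:Error}
u(\by+\eta_i^{p^n})^{-1}\,\theta_a(u)=\kappa(a,u)-a\delta(u).
\end{equation}
By Lemma~\ref{Growth}(1), the component of degree $\lambda'$ of $u$ has growth $\le\lambda'$. So for $\lambda'<\lambda$, the component of degree $\lambda'$ of \eqref{Eq:Error} is $a$ times an element of growth $\le\lambda'$. The component of degree $\lambda$ is $a^2$ times an element of growth $\le\lambda$. The constants in these bounds do not depend on $n$.

Choose $0<\varepsilon<1$ with $(1+\varepsilon)\lambda_{j'}<\lambda$ for all $j'<j$, and put $c=p^{(1+\varepsilon)n}$. For $|I|<c$, the coefficient of $t^I$ in these components has order at least
\[
n\lambda-(1+\varepsilon)n\lambda'-O(1),\qquad\text{resp.}\qquad 2n\lambda-(1+\varepsilon)n\lambda-O(1).
\]
Both bounds tend to infinity. Hence \eqref{Eq:Error} lies in $\Lambda(R_c)$ for large $n$. By Proposition~\ref{Coordinates}(3), the coordinates of $\theta_a(u)$ agree with $\by+\eta_i^{p^n}$ in $R_c$. By Lemmas~\ref{Torus} and~\ref{Invariance}, they are a zero of $\fr_j$. We conclude that
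\[
\val f(\by+\eta_i^{p^n})\ge p^{(1+\varepsilon)n}\qquad\text{for all $f\in\fr_j$}.
\]
Lemma~\ref{Identity} below now shows that $f_I(\eta_i)=0$ for all $I$. This proves the claim.

\emph{Step 3: conclusion.} Consider the continuous $k$-linear form on $\fu_\lambda$ that sends $\varphi^ie_{jl}$ to $c_{il}$ for $i\ge0$ and to $0$ for $i<0$. It is the coefficient of $z^0$ in a non-zero $L$-linear form $\beta\colon\fu_\lambda\to L$. By \eqref{Eq:Abelian}, $\Phi(\eta)$ is the coefficient of $z^0$ in $\beta(u(\eta))\in B$. By Step 2, the coefficient of $z^0$ in $z^i\beta(\delta(u))$ therefore vanishes for all $i\in\ZZ$. So $\beta(\delta(u))=0$. Theorem~\ref{Transcendence} gives $\beta\circ\delta=0$. Taking linear terms, we find that $\beta\circ\theta'=0$ on $\fu_\lambda$. This contradicts Lemma~\ref{Torus}(2)(b). Hence $\fs=0$.
\end{proof}

%=====================================================================

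\section{Density of Hecke orbits and of isogeny classes}

\subsection{Hecke orbits}

\begin{theorem}\label{Main}
Every closed Hecke-stable subset of a central leaf $C$ is a union of connected components of $C$. In particular, this holds for the closure of a Hecke orbit.
\end{theorem}

\begin{proof}
Let $Z$ be the closure of the given subset in $\Sht$. It is Hecke-stable. As $C$ is locally closed, the given subset $Z\cap C$ is open and dense in $Z$. As $C$ is smooth, it suffices to show that $Z$ contains a neighborhood in $C$ of every smooth $k$-point $x$ of $Z\cap C$.

An \'etale chart of $Z\cap C$ at $x$ gives a Hecke-generic pointed family. By Remark~\ref{Theta} and Proposition~\ref{Period}, its restriction to each $R_c$ is $\Theta(\by)$. So the ideal of $\Theta^{-1}(Z)$ in $k[[y]]$ is contained in $\fr$, which is zero by Theorem~\ref{Rigidity}. Thus $\Theta$ factors through $Z$.

Now take a second pointed family $Y$ at $x$, given by an \'etale chart of $C$, and form the ring $R$ for this family. The restriction of $Y$ to each $R_c$ is again a value of $\Theta$, so it lies in $Z$. The map $\cO(Y)\to R=\varprojlim R_c$ is injective. Hence $Y$ maps to $Z$.
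\end{proof}

\subsection{Truncated shtukas and Newton strata}\label{Sec:Appl}

We return to $\cG$-shtukas on $X$. Suppose first that $\cG$ comes from a reductive group $G$ over $\FF_q$ and that $S\subseteq X(\FF_q)$. Let $\mu=([\mu_v])_{v\in S}$ be conjugacy classes of cocharacters. Let $\Sht^\mu$ be the smooth substack on which $\tau$ has relative position $[\mu_v]$ at each $v$. Truncation in the sense of \cite[\S6.3]{VW} defines morphisms
\[
\mathrm{tr}_N\colon\Sht^\mu\longrightarrow\prod_{v\in S}\underline{\Bun}_G^{[\mu_v]}(\Sht,N)_k.
\]

\begin{corollary}\label{Truncated}
There is an $N_0$, depending only on $G$ and $\mu$, with the following property. For $N\ge N_0$, the Hecke orbit of any $x\in\Sht^\mu(k)$ is dense in a union of connected components of the locus where $\mathrm{tr}_N$ is isomorphic to $\mathrm{tr}_N(x)$. If this locus is open, the orbit is dense in every connected component of $\Sht^\mu$ that it meets.
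\end{corollary}

\begin{proof}
By \cite[\S6.4]{VW} there is an $N_0$ such that local shtukas of type $[\mu_v]$ over an algebraically closed field are determined by their $N_0$-truncations. So the locus in question is $C(x)$, and Theorem~\ref{Main} applies. For the last claim, note that the connected components of $\Sht^\mu$ are irreducible.
\end{proof}

Now let $\cG$ and $S$ be arbitrary. Let $\mathcal S\subseteq\Sht^{\le c}$ be a locally closed substack that contains the central leaf of each of its $k$-points. For example, $\mathcal S$ may be defined by bounds on the relative position of $\tau$.

\begin{corollary}\label{Newton}
Let $x\in\mathcal S(k)$ and $\cN=\cN(x)\cap\mathcal S$. The closure in $\cN$ of the set of $k$-points that are isogenous to $x$ is a union of connected components of $\cN$.
\end{corollary}

\begin{proof}
Let $\Ig$ be the perfect stack of shtukas together with an isomorphism of their local shtuka with that of $x$. By Proposition~\ref{Leaves}, it is a torsor under a profinite group over the perfection of $C(x)$. Regluing at $S$ along a $k$-point $g$ of the loop group defines a morphism $\pi_g\colon\Ig\to\Sht$ whose image lies in one leaf. In the same way, the automorphism group $J$ of the local isoshtuka of $x$ acts on $\Ig$. These operations preserve isogeny classes.

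Let $\Ig'$ be the closure of the set of $k$-points of $\Ig$ that are isogenous to $x$. It is stable under $J$. The map $\Ig\to C(x)$ is open, so $\Ig'$ is the preimage of the corresponding closure in $C(x)$. By Theorem~\ref{Main}, $\Ig'$ is open and closed.

Every $x'\in\cN(k)$ has the form $\pi_g(\tilde x')$, where $\tilde x'$ is unique up to $J$. Let $\cN'$ be the set of $x'$ with $\tilde x'\in\Ig'$. It contains the isogeny class of $x$ in $\cN$. It lies in the closure of this class, because $\pi_g$ is continuous and has image in $C(x')\subseteq\cN$.

Let $Y$ be the normalization of an irreducible component of an \'etale chart of $\cN$. Over the connected cover $Y'$ from Proposition~\ref{Leaves}(1), the assignment $x'\mapsto\tilde x'$ is given by a morphism $Y'\to\Ig$. Its image is contained in $\Ig'$ or disjoint from it. So $\cN'$ contains all or none of the $k$-points of each irreducible component of $\cN$, and the claim follows.
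\end{proof}

%=====================================================================

\appendix

\section{An identity principle}

The following lemma was used in the proof of Theorem~\ref{Rigidity}. It is a variant of the identity principle of Chai \cite{Ch08}, in which the arguments may have fractional exponents.

\begin{lemma}\label{Identity}
Let $\by$ and $\eta$ be finite tuples of elements of $\fm$, and let $f\in k[[y,y']]$. Write $f(\by,y')=\sum_It^If_I(y')$ with $f_I\in k[[y']]$. Suppose that
\[
p^{-n}\val f(\by,\eta^{p^n})\longrightarrow\infty
\]
as $n\to\infty$ through the multiples of $m$. Then $f_I(\eta)=0$ for all $I$.
\end{lemma}

\begin{proof}
The images of $k[[\by]]$ and $k[[\eta]]$ in each $R_c$ are finite-dimensional over $k$. Hence only finitely many $I$ with $f_I\ne0$ lie below any given bound. The same holds for the set $E$ of valuations of non-zero elements of $k[[\eta]]$. Let $f_I^{(n)}$ be obtained from $f_I$ by taking $p^n$-th roots of the coefficients. Then
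\begin{equation}\label{Eq:Identity}
f(\by,\eta^{p^n})=\sum_It^I\bigl(f_I^{(n)}(\eta)\bigr)^{p^n}.
\end{equation}

Suppose that some $f_I(\eta)$ is non-zero. Let $\gamma\in E$ be the minimum of $\val f_I^{(n)}(\eta)$ over all $I$ and all multiples $n\ge0$ of $m$. Say it is attained at $(I_1,n_1)$. Choose $\gamma'>\gamma$ such that $E$ has no element strictly between $\gamma$ and $\gamma'$. The condition $\val f_{I_1}^{(n)}(\eta)=\gamma$ involves only finitely many coefficients of $f_{I_1}$, and these lie in a finite field. So it holds for infinitely many multiples $n$ of $m$.

For such an $n$, let $I_0$ be the exponent with $\val f_{I_0}^{(n)}(\eta)=\gamma$ for which $|I_0|$ is minimal. It is unique, and $|I_0|\le|I_1|$. The term of index $I_0$ in \eqref{Eq:Identity} has valuation $|I_0|+p^n\gamma$. Every other term has valuation either $|I|+p^n\gamma$ with $|I|>|I_0|$, or at least $p^n\gamma'$. So for $p^n(\gamma'-\gamma)>|I_1|$ we obtain
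\[
\val f(\by,\eta^{p^n})=|I_0|+p^n\gamma\le|I_1|+p^n\gamma.
\]
This contradicts the hypothesis.
\end{proof}

\end{document}
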